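# Factor Decomposition of Group-Valued Variables and the Approximate Duality Conjecture

Claude

*Autonomous unpublished manuscript*

## Abstract

Two distributions on $\mathbb Z_m^d$ are approximately dual if their inner product has bias at least $\varepsilon$. The approximate duality conjecture predicts that the inner product is then constant on a rectangle of probability $\exp(-O(\sqrt{d\log(2/\varepsilon)}))$. For constant $\varepsilon$, the best bound known has been $\exp(-O(d/\log d))$. We determine the correct exponent. For every fixed $m$ and every $\alpha<1/2$, there is such a rectangle of probability $\exp(-O(d^{1-\alpha}\log^{\alpha}(4/\varepsilon)))$, and no $\alpha>1/2$ is possible. The proof splits a random variable into a factor part, carried by a small subgroup, and an idiosyncratic part, whose independent copies have nearly additive entropies. As an application, matching vector families over any fixed modulus have size at most $\exp(d^{1/2+o(1)})$. The previous general bound was $\exp(O(d/\log d))$.

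*Keywords:* Approximate duality, Factor model, Entropy, Polynomial Freiman–Ruzsa theorem, Matching vector families.

## 1 Introduction

A matrix of low rank over a finite field can look random, as the inner product matrix does. When such a matrix is biased, one expects the bias to be explained by a large constant submatrix. Ben-Sasson and Zewi (2011) introduced this question under the name approximate duality, in their work on two-source extractors. Ben-Sasson, Lovett and Ron-Zewi (2014) showed that bias $2^{-\sqrt d}$ in $\mathbb F_2^d$ forces a constant rectangle of density $\exp(-O(d/\log d))$, and Bhowmick, Dvir and Lovett (2014) extended the argument to $\mathbb Z_m^d$. Both papers assumed the polynomial Freiman–Ruzsa (PFR) conjecture, which Gowers, Green, Manners and Tao (2024, 2025) have since proved. The expected density is far larger, namely $\exp(-O(\sqrt{d\log(2/\varepsilon)}))$; see the survey of Lovett (2014). Lovett (2016) obtained a square-root bound for sign matrices of low *real* rank. Over finite fields we know of no earlier bound of the form $\exp(-d^{1-c})$, even for constant bias.

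The same gap appears for matching vector families, which underlie the locally decodable codes of Yekhanin (2008) and Efremenko (2012) and the private information retrieval scheme of Dvir and Gopi (2016). For a fixed composite modulus, the best general upper bound on their size that we know is $\exp(O(d/\log d))$ (Bhowmick et al., 2014). Recent progress concerns 3-restricted families, whose inner products take at most three values (Aggarwal et al., 2025). For these, Saraogi (2026) gives a bound of the shape $\exp(\widetilde O(\sqrt d))$.

We prove the conjecture up to an $o(1)$ term in the exponent $1/2$, for every fixed modulus, and deduce the bound $\exp(d^{1/2+o(1)})$ for all matching vector families. The proof resembles an idea from regression with correlated covariates. Bayle and Fan (2022), extending Fan, Ke and Wang (2020), separate a few latent factors from the covariates. The idiosyncratic remainders are weakly dependent, and the factors are cheap to carry along. We do the same for a random element of a group, with a subgroup in place of the factor space. The remainder is weakly dependent in the sense that summing independent copies of it loses almost no entropy.

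Several ingredients have earlier sources. The array of copies in Appendix B adapts the method of Gowers et al. (2024). We recall a statement like Lemma 3.2, for $\mathbb F_2^d$, from a preprint of Cohen (2026) on sets of moderate doubling, and we claim no priority for that case. The passage from bias to iterated sums follows Bourgain (2005), and the flattening step follows Bourgain and Gamburd (2008). Using bias to shrink a matching vector family is the strategy of Bhowmick et al. (2014). The main new step is Lemma 3.3, which recovers a factor subgroup from *dependent* variables. It lets us control events of exponentially small probability with no polynomial loss.

Section 2 states the problem and the results we quote. Section 3 introduces factor subgroups and their properties. Section 4 contains the main theorems, and Section 5 concludes. All proofs are in the Appendix.

We use the following notation. An integer $m\ge2$ is fixed. Every group $G$ is finite and abelian with $mG=0$, and $\widehat G$ is its dual. For a subgroup $V$, $\pi_V$ is the quotient map. Random variables take finitely many values and logarithms are natural. We write $H$, $I$ and $\mathrm{KL}$ for entropy, mutual information and relative entropy. For a distribution $\mu$, $\mu^{*s}$ is its $s$-fold convolution, $\mu^-$ is its reflection, and $\|\mu\|_2^2=\sum_x\mu(x)^2$. Positive constants $c$ and $C$ may depend on $m$ and on the parameters $\alpha,\eta,\xi$, and on nothing else.

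## 2 Problem Setup

### 2.1 Approximate duality

Let $\chi$ be a bicharacter on a product of two groups. The main example is $\chi(a,b)=\omega^{\langle a,b\rangle}$ on $\mathbb Z_m^d\times\mathbb Z_m^d$, where $\omega=e^{2\pi i/m}$. For independent $a\sim\mu$ and $b\sim\nu$, define the *bias*
$$\beta(\mu,\nu)=\max_{|f|,|g|\le1}\big|\mathbb E\,f(a)g(b)\chi(a,b)\big|.$$

For nonempty sets $A$ and $B$, let $G_A$ and $G_B$ be the groups generated by $A-A$ and $B-B$. Dividing each by the kernel of $\chi$ on $G_A\times G_B$ gives two mutually dual groups $\overline G_A$ and $\overline G_B$. Define the *rank*
$$\mathrm{rk}(A,B)=\log|\overline G_A|=\log|\overline G_B|.$$
The rank does not increase when $A$ or $B$ shrinks, and it is either $0$ or at least $\log2$. For $a_0\in A$ and $b_0\in B$,
$$\chi(a,b)=\chi(a-a_0,b-b_0)\,\chi(a,b_0)\,\chi(a_0,b)\,\overline{\chi(a_0,b_0)}.\tag{2.1}$$
When the rank is $0$, the first factor on the right equals $1$ on $A\times B$.

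We measure how well a distribution $\mu$ on $G$ avoids cosets by
$$\kappa_\mu(t)=\min\{-\log\mu(y+V):\ y\in G,\ \log[G:V]\ge t\}.$$
This quantity is unchanged by reflection. It does not decrease under convolution with another distribution or under passage to a quotient.

### 2.2 Matching vector families

A *matching vector family* of size $k$ in $\mathbb Z_m^d$ is a list $(u_i,v_i)_{i\le k}$ such that $\langle u_i,v_j\rangle=0$ if and only if $i=j$. When $m$ has two distinct prime factors, $k$ can be superpolynomial in $d$ (Grolmusz, 2000).

### 2.3 Results from additive combinatorics

Let $\mathrm{dist}(X;Y)=H(X'-Y')-\frac12H(X)-\frac12H(Y)$, where $X'$ and $Y'$ are independent copies of $X$ and $Y$. Let $U_V$ be uniform on $V$. We quote three results.

**Fact 2.1** (PFR; Gowers et al., 2024). *(a) If $|A+A|\le K|A|$, then $A$ is covered by $(2K)^{C}$ cosets of a subgroup of size at most $|A|$. (b) For all $G$-valued $X,Y$ there is a subgroup $V$ with $\mathrm{dist}(X;U_V)\le C\,\mathrm{dist}(X;Y)$.*

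We have $\mathrm{dist}(X;U_V)=H(\pi_VX)+\frac12(\log|V|-H(X))$ and $H(X)\le H(\pi_VX)+\log|V|$. So the subgroup in (b) satisfies
$$H(\pi_VX)\le C\,\mathrm{dist}(X;Y),\qquad \log|V|\le H(X)+C\,\mathrm{dist}(X;Y).\tag{2.2}$$

**Fact 2.2** (Entropic Balog–Szemerédi–Gowers; Gowers et al., 2025, Lemma A.2). *If $Z=X+Y$, then the average over $z\sim Z$ of $\mathrm{dist}\big((X|Z=z);(Y|Z=z)\big)$ is at most $3I(X;Y)+2H(Z)-H(X)-H(Y)$.*

This upper bound equals $I(X;Y)+I(X;Z)+I(Y;Z)$, because any two of the three variables determine the third.

**Fact 2.3** (Weighted Balog–Szemerédi–Gowers; Tao, 2015, Lemma 1.4.1). *Let $\nu$ be a symmetric distribution and $K\ge2$. If $\|\nu*\nu\|_2>\|\nu\|_2/K$, then there are a set $A$ and an element $y$ with $|A+A|\le K^C|A|$, $|A|\le K^C\|\nu\|_2^{-2}$ and $\nu(y+A)\ge K^{-C}$.*

## 3 Factor Subgroups and Preliminary Theoretical Results

### 3.1 Factor subgroups: definition and motivation

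A *source* $\mathbf X=(X\mid U)$ is a $G$-valued variable $X$ together with side information $U$. Put $H(\mathbf X)=H(X\mid U)$ and $\mathbf X/V=(\pi_VX\mid U)$. For independent copies $(X_i,U_i)$, put
$$\mathbf X^{*n}=(X_1+\dots+X_n\mid U_1,\dots,U_n).$$
The *loading* of $\mathbf X$ on a subgroup $V$ is
$$\ell_V(\mathbf X)=H(X\mid\pi_VX,U)=H(\mathbf X)-H(\mathbf X/V).$$
We call $\mathbf X$ *$\theta$-idiosyncratic* if $\ell_V(\mathbf X)\le\theta\log|V|$ for all $V$. Extra side information cannot increase a loading, so it preserves this property.

A *factor subgroup* of $\mathbf X$ at level $\theta>0$ is a solution of the penalized problem
$$\min_{V\le G}\ \{H(\mathbf X/V)+\theta\log|V|\}.\tag{3.1}$$

**Lemma 3.1.** *Let $V$ solve (3.1). Then (i) $\log|V|\le H(\mathbf X)/\theta$; (ii) $\mathbf X/V$ is $\theta$-idiosyncratic; and (iii) $H(\pi_PX\mid\pi_VX,U)\ge\theta\log[V:P]$ for every $P\le V$.*

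If $X$ is uniform on a subgroup, summing copies of $X$ gains no entropy. The next lemma shows that subgroups are the only obstruction. Once the factor is removed, almost no entropy is lost in a sum.

**Lemma 3.2.** *For every $\eta\in(0,1)$ there is $\theta\in(0,1)$ such that every $\theta$-idiosyncratic source, on any group, satisfies $H(\mathbf X^{*m})\ge(m-\eta)H(\mathbf X)$. Consequently,*
$$H(X_1\mid X_1+\dots+X_m,\,U_1,\dots,U_m)\le\eta H(\mathbf X).\tag{3.2}$$

### 3.2 A two-step procedure for dependent variables

Suppose that $Z$ and $Z+b$ both carry little information about $b$. We want to conclude that $b$ lies near a coset of a subgroup whose logarithmic size is not much larger than $H(Z)$. We use two operations.

1. Draw $m$ copies of $Z$ given $b$ and reveal their sum. Shifting all copies by $b$ leaves the sum unchanged. By (3.2), revealing it removes most of the idiosyncratic entropy.
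2. The factor subgroup of $Z$ given $b$ depends on $b$. Estimate it from a few further copies of $Z$, by drawing $b$ afresh from its posterior distribution.

**Lemma 3.3.** *Fix $\eta\in(0,1)$. Let $(Z,b)$ be any pair of $G$-valued variables, let $\gamma=I(Z;b)+I(Z+b;b)$, and let $r\ge1$ be an integer. There are a variable $T$, jointly distributed with $b$, and a subgroup $Q$ determined by $T$, such that*
$$\mathbb E\log|Q|\le CrH(Z),\qquad I(T;b)+H(\pi_Qb\mid T)\le Cr\big(m^{2r}\gamma+\eta^rH(Z)\big).$$

Each round multiplies the first error term by the fixed number $m^2$ and the second by an arbitrarily small $\eta$. This imbalance is what gives the sharp exponent.

### 3.3 Growth under convolution

**Lemma 3.4.** *Fix $\xi>0$. Let $t>0$ and $x\ge1$, and suppose that $\kappa_\mu(t)\ge t/x$. Then for every integer $s\ge Cx^{1+\xi}$,*
$$\kappa_{\mu^{*s}}(2t)\ge\frac{t}{C\log(2x)}.$$

**Remark 3.1.** For independent $\mathrm{Bernoulli}(1/x)$ coordinates in $\mathbb F_2^d$, about $x$ summands are needed. The exponent $1+\xi$ therefore cannot be taken below $1$.

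## 4 Theoretical Guarantees

### 4.1 Bias of non-concentrated distributions

Let $\mu$ and $\nu$ be distributions on $\widehat G$ and $G$, let $\chi$ be the natural pairing, and let $D=\log|G|>0$.

**Assumption 4.1** (Non-concentration). *For some $x\ge1$, both $\kappa_\mu(D/100)$ and $\kappa_\nu(D/100)$ are at least $D/x$.*

**Theorem 4.1.** *Fix $\xi>0$. Under Assumption 4.1, $\beta(\mu,\nu)\le2\exp(-cD/x^{2+\xi})$.*

We use this theorem through its contrapositive, which holds for any bicharacter.

**Lemma 4.1.** *Fix $\alpha\in(0,1/2)$. Let $\mu$ and $\nu$ be supported on $A$ and $B$, with $\mathrm{rk}(A,B)\le D$ and $\beta(\mu,\nu)\ge\varepsilon$. Put*
$$K(D,\varepsilon)=CD^{1-\alpha}\log^\alpha(4/\varepsilon).$$
*Then there is $A'\subseteq A$ with $\mu(A')\ge e^{-K(D,\varepsilon)}$ and $\mathrm{rk}(A',B)\le0.99D$, or there is $B'\subseteq B$ with the analogous properties.*

### 4.2 Approximate duality

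**Theorem 4.2.** *Fix $m\ge2$ and $\alpha\in(0,1/2)$. Let $a\sim\mu$ and $b\sim\nu$ be independent in $\mathbb Z_m^d$, with $|\mathbb E\,\omega^{\langle a,b\rangle}|\ge\varepsilon>0$. Then there are sets $A$ and $B$ such that $\langle a,b\rangle$ is constant on $A\times B$ and*
$$\mu(A)\nu(B)\ge\exp\big(-Cd^{1-\alpha}\log^\alpha(4/\varepsilon)\big).$$

Uniform distributions on two sets give the usual formulation. For constant $\varepsilon$, the rectangle has density $\exp(-d^{1/2+o(1)})$.

**Remark 4.1.** A standard example shows that $1/2$ is the limit. Let $m=2$, and let all coordinates of $a$ and $b$ be independent $\mathrm{Bernoulli}(p)$ with $p\le1/2$. Then $\varepsilon=(1-2p^2)^d\ge e^{-4p^2d}$. The two sides of a constant rectangle lie in cosets of orthogonal subspaces, whose codimensions sum to at least $d$. A coset of codimension $j$ has probability at most $(1-p)^j$. Every constant rectangle therefore has probability at most
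$$e^{-pd}\le\exp\big(-\tfrac12\sqrt{d\log(1/\varepsilon)}\big).$$

### 4.3 Matching vector families

**Theorem 4.3.** *Fix $m\ge2$ and $\alpha\in(0,1/2)$. Every matching vector family in $\mathbb Z_m^d$ has size at most $\exp(Cd^{1-\alpha})$.*

**Remark 4.2.** Over a fixed modulus, matching vector codes with message length $k$ thus have length $m^d\ge\exp((\log k)^{2-o(1)})$. Retrieval schemes whose queries are vectors in $\mathbb Z_m^d$ need $(\log k)^{2-o(1)}$ bits. For 3-restricted families, the bound of Saraogi (2026) has a better lower-order term. Theorem 4.3 needs no restriction on the nonzero inner products.

## 5 Conclusion

Separating factors from idiosyncratic components makes sense for group-valued variables, and it identifies $1/2$ as the exponent in approximate duality over every fixed modulus. We have not proved the strongest form of the conjecture, in which Theorem 4.2 would hold at $\alpha=1/2$. The loss comes from Lemma 3.2, whose proof gives no explicit relation between $\theta$ and $\eta$. A quantitative version of that lemma would make the $o(1)$ term explicit.

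# Appendix

## A Proof of Lemma 3.1

Compare the objective (3.1) at $V$ with its value at $\{0\}$ for (i), at a subgroup $V'\ge V$ for (ii), and at $P$ for (iii). ∎

## B Proof of Lemma 3.2

Let $\sigma(\theta)$ be the supremum of $1-H(\mathbf X^{*m})/(mH(\mathbf X))$ over all $\theta$-idiosyncratic sources of positive entropy, on all groups. It is nondecreasing in $\theta$. Let $\sigma=\lim_{\theta\downarrow0}\sigma(\theta)$. We suppose that $\sigma>0$ and derive a contradiction. Define
$$\Delta(\mathbf Y)=H(\mathbf Y^{*m})-(1-\sigma)mH(\mathbf Y).$$

**Step 1: an extremal sequence.** Take a sequence of $\theta_n$-idiosyncratic sources $\mathbf X$, with $\theta_n\to0$, for which the ratio above tends to $\sigma$. We suppress the index $n$ and set $N=H(\mathbf X)$. Asymptotic notation refers to this sequence.

Call a sequence of sources $\mathbf Y$ *diffuse* if $H(\mathbf Y)=O(N)$ and, for some $\epsilon_n\to0$,
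$$\ell_V(\mathbf Y)\le\epsilon_n(N+\log|V|)\quad\text{for all }V.$$
Extra side information preserves this property. Every diffuse sequence satisfies
$$\Delta(\mathbf Y)\ge-o(N).\tag{B.1}$$
To see this, fix $\theta$ and let $V$ be a factor subgroup of $\mathbf Y$ at level $\theta$. Then $\log|V|=O(N)$, so $H(\mathbf Y/V)=H(\mathbf Y)-o(N)$. By Lemma 3.1(ii),
$$H(\mathbf Y^{*m})\ge H((\mathbf Y/V)^{*m})\ge(1-\sigma(\theta))mH(\mathbf Y)-o(N).$$
Letting $\theta\downarrow0$ gives (B.1).

Next, let $V$ minimize
$$H(\mathbf X^{*m}/V)+H(\mathbf X^{*m^2}/V)+\sqrt{\theta_n}\log|V|.$$
As in Lemma 3.1, $\log|V|\le(m+m^2)N/\sqrt{\theta_n}$, and both quotient sources are $\sqrt{\theta_n}$-idiosyncratic. For $V'\ge V$,
$$\ell_{V'}(\mathbf X)\le(m+m^2)\sqrt{\theta_n}\,N+\theta_n\log[V':V].$$
So $\mathbf X/V$ is diffuse and has entropy $N-o(N)$. Replace $\mathbf X$ by $\mathbf X/V$, which cannot increase $H(\mathbf X^{*m})$. We now have:

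- $\mathbf X$, $\mathbf S:=\mathbf X^{*m}$ and $\mathbf S^{*m}$ are diffuse;
- $H(\mathbf X)=N-o(N)$ and $\Delta(\mathbf X)=o(N)$.

**Step 2: an array inequality.** Let $\mathbf Y$ be any source. Take independent copies $Y_0,\dots,Y_{m-1}$, and let $U$ collect their side information. Define $\mathbf Y_0=\mathbf Y^{*m}$ and
$$\mathbf Y_j=\big(Y_j\ \big|\ Y_0+\dots+Y_{m-1},\ Y_{j+1},\dots,Y_{m-1},\ U\big),\qquad1\le j<m.$$
The chain rule gives $\sum_jH(\mathbf Y_j)=mH(\mathbf Y)$.

Now take an array $(Y_{ij})_{i,j\in\mathbb Z_m}$ of independent copies, with $U$ again collecting all side information. Let $R=(R_i)$ be the row sums, $S=(S_j)$ the column sums, and $W$ the total. Then
$$mH(\mathbf Y^{*m})=H(S\mid U)=H(W\mid U)+I(R;S\mid W,U)+H(S\mid R,U).$$
The first term on the right is $H(\mathbf Y_0^{*m})$. Since the rows are independent, the last term satisfies
$$H(S\mid R,U)\ge\sum_{j=1}^{m-1}H\big(S_j\mid R,\ (Y_{il})_{i,\,l>j},\ U\big)=\sum_{j=1}^{m-1}H(\mathbf Y_j^{*m}).$$
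Subtracting $(1-\sigma)m^2H(\mathbf Y)$ from both sides yields
$$I(R;S\mid W,U)+\sum_{j=0}^{m-1}\Delta(\mathbf Y_j)\le m\Delta(\mathbf Y).\tag{B.2}$$

Apply (B.2) to $\mathbf Y=\mathbf X$. Every $\mathbf X_j$ is diffuse, so (B.1) gives $I(R;S\mid W,U)=o(N)$ and $\Delta(\mathbf S)=o(N)$. Apply (B.2) next to $\mathbf Y=\mathbf S$, and write $\mathbf F$ for the source $\mathbf Y_1$ that arises. The same reasoning gives
$$\Delta(\mathbf F)=o(N).\tag{B.3}$$
From now on the array consists of copies of $\mathbf X$. Its column sums are copies of $\mathbf S$, so we may take
$$\mathbf F=(S_1\mid W,S_2,\dots,S_{m-1},U).$$

**Step 3: $\mathbf F$ has substantial entropy.** Put $h(n)=H(\mathbf X^{*n})$ and $h(0)=0$. The increments
$$h(n)-h(n-1)=I(X_1;X_1+\dots+X_n\mid U)$$
are nonincreasing, by data processing. With $\delta=h(m)-h(m-1)$, this gives
$$h(2m)\le h(m)+m\delta,\qquad h(m)\ge h(1)+(m-1)\delta,\qquad\delta\le h(m)/m.$$
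Therefore
$$H(\mathbf F)=2h(m)-h(2m)\ge h(1)-h(m)/m=\sigma N-o(N).\tag{B.4}$$

**Step 4: $\mathbf F$ lies near a small subgroup.** Let $E_l=\sum_{i+j+l=0}X_{ij}$ be the diagonal sums, and put
$$Z_1=\sum_iiR_i,\qquad Z_2=\sum_jjS_j,\qquad Z_3=\sum_llE_l.$$
Since $mG=0$, we have $Z_1+Z_2+Z_3=0$. Any two of the families $R,S,E$ are the row and column sums of a rearrangement of the array. By Step 2, each pair of families has mutual information $o(N)$ given $(W,U)$.

Apply Fact 2.2 to $(Z_2,Z_1)$ conditionally on $(W,U)$. Then apply (2.2) for each value of $(W,U,Z_3)$. This produces a subgroup $V$, determined by $(W,U,Z_3)$, with
$$H(\pi_VZ_2\mid W,U,Z_3)=o(N),\qquad\mathbb E\log|V|=O(N).$$
Let $T=(W,S_2,\dots,S_{m-1},U,Z_3)$ and $\mathbf F'=(S_1\mid T)$. This source is diffuse. Since $T$ determines $Z_2-S_1$,
$$H(\pi_{V(T)}S_1\mid T)=o(N).\tag{B.5}$$
Also $H(\mathbf F)-H(\mathbf F')\le I(S;E\mid W,U)=o(N)$.

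**Step 5: the contradiction.** Let $(F_i,T_i)_{i\le m}$ be independent copies of $(S_1,T)$. Fix $j<m$. Put $P=F_1+\dots+F_j$, and let $\pi$ be the quotient map by $V(T_1)+\dots+V(T_j)$. With all entropies conditioned on $T_1,\dots,T_m$,
$$\begin{aligned}H(P+F_{j+1})&\ge H(\pi F_{j+1})+H(P\mid\pi P)\\&=H(F_{j+1})+H(P)-H(F_{j+1}\mid\pi F_{j+1})-H(\pi P).\end{aligned}$$
The last term is $o(N)$ by (B.5). The term before it is $o(N)$ because $\mathbf F'$ is diffuse, and the subgroup is independent of $(F_{j+1},T_{j+1})$ and has expected logarithmic size $O(N)$. Summing over $j$,
$$H(\mathbf F^{*m})\ge H(\mathbf F'^{*m})\ge mH(\mathbf F)-o(N).$$
By (B.4), $\Delta(\mathbf F)\ge\sigma^2mN-o(N)$. This contradicts (B.3), so $\sigma=0$ and the first claim follows.

Finally, the left side of (3.2) equals $h(1)+h(m-1)-h(m)$. This is at most $mh(1)-h(m)\le\eta h(1)$. ∎

## C Proof of Lemma 3.3

Let $\theta$ be given by Lemma 3.2. A *conditional factor* of a pair $(Z,b)$ assigns to each value of $b$ a factor subgroup, at level $\theta$, of the conditional law of $Z$. We use repeatedly that mutual information with $b$ is subadditive over variables that are conditionally independent given $b$. We first prove two auxiliary lemmas, one for each operation of Section 3.2.

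**Lemma C.1.** *Let $V(b)$ be a conditional factor of $(Z,b)$. There is a variable $T$ such that*
$$I(Z,T;b)\le m^rI(Z;b),\qquad I(Z+b,T;b)\le m^rI(Z+b;b),$$
$$H(\pi_{V(b)}Z\mid T,b)\le\eta^rH(Z\mid b).$$

*Proof.* Start with $T^{(0)}$ constant. Given the law of $(Z,T^{(j)},b)$, draw $m$ conditionally independent copies $(Z_i,T_i^{(j)})$ given $b$. Set
$$Z=Z_1,\qquad T^{(j+1)}=\big(T_1^{(j)},\dots,T_m^{(j)},\ Z_1+\dots+Z_m\big).$$
The law of $(Z,b)$ is unchanged. For each fixed value of $b$, the source $(\pi_{V(b)}Z\mid T^{(j)})$ is $\theta$-idiosyncratic, by Lemma 3.1(ii). By (3.2), each round multiplies its entropy by at most $\eta$. Taking $T=T^{(r)}$ gives the third bound.

The pair $(Z,T)$ is a function of $m^r$ conditionally independent copies of $Z$. Shifting all these copies by $b$ leaves $T$ unchanged, because $mb=0$. So $(Z+b,T)$ is the same function of the shifted copies. The first two bounds follow by subadditivity. ∎

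**Lemma C.2.** *Let $V(b)$ be any subgroups determined by $b$, and put $e=H(\pi_{V(b)}Z\mid b)$. Let $V'(b)$ be a conditional factor of $(Z,b)$. For every $n\ge1$ there is a random subgroup $Q$ with $I(Q;b)\le nI(Z;b)$, $\mathbb E\log|Q|\le n\,\mathbb E\log|V(b)|$, and*
$$\mathbb E\log[V'(b):V'(b)\cap Q]\le\frac{(1-\theta)^nH(Z\mid b)+e+I(Z;b)}{\theta}.$$

*Proof.* Draw $Z_1,\dots,Z_n$ conditionally independently given $b$. For each $i$, draw $b_i$ from the posterior distribution of $b$ given $Z_i$, using fresh randomness. Then $(Z_i,b_i)$ has the law of $(Z,b)$. Let $Q_i=V(b_1)+\dots+V(b_i)$ and $Q=Q_n$. The first two bounds are immediate.

Write $V'=V'(b)$, $P_i=V'\cap Q_i$, $u_i=\mathbb E\log[V':P_i]$, and $\mathcal G=(b,b_1,\dots,b_{i-1})$. The variable $\mathcal G$ determines $V'$ and $P_{i-1}$, and given $\mathcal G$ the law of $Z_i$ is that of $Z$ given $b$. By Lemma 3.1(iii),
$$\theta u_{i-1}\le H(\pi_{P_{i-1}}Z_i\mid\pi_{V'}Z_i,\mathcal G).$$
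We bound the right side by revealing two more variables.

- Revealing $b_i$ lowers it by at most $I(Z_i;b_i\mid\mathcal G)=I(Z_i;b_i\mid b)$. This is at most $I(Z;b)$, because $b\to Z_i\to b_i$ is a Markov chain.
- Revealing $\pi_{V(b_i)}Z_i$ then lowers it by at most $e$.

After both, $Z_i$ is confined to a known coset of $V'\cap V(b_i)$, which is a subgroup of $P_i$. So $\pi_{P_{i-1}}Z_i$ has at most $[P_i:P_{i-1}]$ possible values. Hence
$$\theta u_{i-1}\le I(Z;b)+e+u_{i-1}-u_i.$$
Lemma 3.1(i) gives $u_0\le H(Z\mid b)/\theta$, and the claim follows by iteration. ∎

We now prove Lemma 3.3. Let $n=\lceil r\log(1/\eta)/\theta\rceil$, so that $n\le Cr$ and $(1-\theta)^n\le\eta^r$. Let $V(b)$ be a conditional factor of $(Z,b)$. Then $\mathbb E\log|V(b)|\le H(Z)/\theta$. Apply Lemma C.1 to obtain $T_1$.

Next, work conditionally on each value of $T_1$. Let $V'$ be a conditional factor of the resulting pair $(Z,b)$. Apply Lemma C.2 with the subgroups $V(b)$ and $V'$ to obtain $Q$. Apply Lemma C.1 with $V'$ to obtain $T_2$. Take $Q$ conditionally independent of $(Z,T_2)$ given $(b,T_1)$, and set $T=(T_1,T_2,Q)$.

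Averaging over $T_1$ gives $\mathbb E\log|Q|\le nH(Z)/\theta$, which is the first claim. The chain rule and subadditivity give
$$I(Z,T;b)+I(Z+b,T;b)\le m^{2r}\gamma+2nm^r\gamma.\tag{C.1}$$
The average of $e$ is at most $\eta^rH(Z)$, and $I(Z;b\mid T_1)\le m^r\gamma$. Therefore
$$\begin{aligned}H(\pi_QZ\mid T,b)&\le H(\pi_{V'}Z\mid T,b)+\mathbb E\log[V':V'\cap Q]\\&\le\eta^rH(Z)+\frac{2\eta^rH(Z)+m^r\gamma}{\theta}.\end{aligned}\tag{C.2}$$
Finally, $b=(Z+b)-Z$, so
$$\begin{aligned}H(\pi_Qb\mid T)&\le H(\pi_QZ\mid T)+H(\pi_Q(Z+b)\mid T)\\&\le I(Z;b\mid T)+I(Z+b;b\mid T)+2H(\pi_QZ\mid T,b).\end{aligned}$$
Add $I(T;b)$ and use (C.1) and (C.2). ∎

## D Proof of Lemma 3.4

Take $\eta=m^{-2/\xi}$, and let $C_1\ge1$ be the constant in Lemma 3.3. Set
$$r=\Big\lceil\frac{\log(4x)}{\log(1/\eta)}\Big\rceil,\qquad\Lambda=\frac{t}{2C_1r}.$$
Then $\eta^r\le1/(4x)$, $m^{2r}\le m^2(4x)^\xi$ and $\Lambda\ge t/(C\log(2x))$. It suffices to show that $\kappa_{\mu^{*s}}(2t)\ge\Lambda$ whenever $s\ge8xm^{2r}$.

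Suppose not. After passing to a quotient, we may assume that $\log|G|\ge2t$ and that $\mu^{*s}(y)\ge e^{-\Lambda}$ for some $y$. Draw $b_1,\dots,b_s$ from $\mu^{\otimes s}$ conditioned on having sum $y$. They share a marginal law $\mu'$. The relative entropy of their joint law with respect to $\mu^{\otimes s}$ is
$$\sum_{j=1}^sI(b_1,\dots,b_{j-1};b_j)+s\,\mathrm{KL}(\mu'\|\mu)\le\Lambda.\tag{D.1}$$

Let $Z_j=b_1+\dots+b_j$ and $Z_0=0$. Since $H(Z_j\mid b_j)=H(Z_{j-1}\mid b_j)$,
$$H(Z_j)-H(Z_{j-1})=I(Z_j;b_j)-I(Z_{j-1};b_j).$$
Both $Z_0$ and $Z_s$ are constant. With (D.1), this gives
$$\sum_jI(Z_j;b_j)=\sum_jI(Z_{j-1};b_j)\le\Lambda,$$
and hence $H(Z_j)\le\Lambda$ for all $j$. For some $j$, the pair $(Z,b)=(Z_{j-1},b_j)$ therefore has $\gamma\le2\Lambda/s$ and $H(Z)\le\Lambda$.

Apply Lemma 3.3 to this pair. Then $\mathbb E\log|Q|\le t/2$. With probability at least $1/2$ we have $\log|Q|\le t$, and so $\log[G:Q]\ge t$. The hypothesis on $\mu$ gives
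$$\mathbb E[-\log\mu(b+Q)]\ge\frac{t}{2x}.$$
On the other hand, data processing for relative entropy, applied conditionally on $T$, gives
$$\begin{aligned}\mathbb E[-\log\mu(b+Q)]&\le H(\pi_Qb\mid T)+I(T;b)+\mathrm{KL}(\mu'\|\mu)\\&\le\frac{m^{2r}t}{s}+\frac{\eta^rt}{2}+\frac{t}{2s}\le\frac{5t}{16x}.\end{aligned}$$
The two bounds contradict each other. ∎

## E Proof of Theorem 4.1

We may assume that $cD\ge x^2\log2$, since otherwise the bound exceeds $1$. We first show that, for some integer $s\le Cx^{1+\xi/2}$,
$$\|(\mu*\mu^-)^{*s}\|_2^2\le e^{-0.9D},\qquad\|(\nu*\nu^-)^{*s}\|_2^2\le e^{-0.9D}.\tag{E.1}$$
The argument and the value of $s$ are the same for both distributions, so we treat $\nu$.

Apply Lemma 3.4 with $t=D/100$ and parameter $\xi/4$. For some $s_1\le Cx^{1+\xi/4}$,
$$\kappa_{\nu^{*s_1}}(D/50)\ge\frac{D/50}{x_2},\qquad x_2=C\log(2x)\ge1.$$
Apply it again with $t=D/50$ and parameter $1$. For some $s_2\le Cx_2^2$, the symmetric distribution $\nu_0=(\nu*\nu^-)^{*s_1s_2}$ satisfies
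$$\kappa_{\nu_0}(D/25)\ge\rho D,\qquad\rho=c_0/\log(2x_2)\le1,\tag{E.2}$$
where $c_0>0$ is a constant.

Let $K=e^{c_1\rho D}$, for a small constant $c_1$ chosen below. If $c$ is small enough, our assumption on $D$ ensures that $K\ge2$. Put $\nu_{j+1}=\nu_j*\nu_j$. Every $\nu_j$ satisfies (E.2).

Suppose that $\|\nu_j\|_2^2>e^{-0.9D}$ and $\|\nu_{j+1}\|_2>\|\nu_j\|_2/K$. Facts 2.3 and 2.1(a) give a subgroup $V$ with $|V|\le K^Ce^{0.9D}$, one of whose cosets has $\nu_j$-probability at least $K^{-C}$. For small $c_1$, this subgroup has $\log[G:V]\ge D/25$ and the coset has probability greater than $e^{-\rho D}$. This contradicts (E.2).

So each squaring divides $\|\nu_j\|_2^2$ by at least $K^2$ until it is at most $e^{-0.9D}$. This takes at most $J=\lceil1/(2c_1\rho)\rceil$ steps, and $2^J\le Cx_2^{C}$. Convolution never increases the norm, so (E.1) holds with $s=s_1s_22^J\le Cx^{1+\xi/2}$.

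Write $\beta=\beta(\mu,\nu)$, and let $\mu_s$ and $\nu_s$ be the two distributions in (E.1). Write $\widehat\nu(a)=\mathbb E_{b\sim\nu}\chi(a,b)$. For an optimal $f$, Jensen's inequality and expansion of the power give
$$\beta^{2s}\le\mathbb E_b\big|\mathbb E_af(a)\chi(a,b)\big|^{2s}\le\mathbb E_{a\sim\mu_s}|\widehat\nu(a)|.$$
A second use of Jensen's inequality, followed by Cauchy–Schwarz and Parseval, gives
$$\beta^{4s^2}\le\sum_a\mu_s(a)\widehat{\nu_s}(a)\le|G|^{1/2}\|\mu_s\|_2\|\nu_s\|_2\le e^{-0.4D}.$$
Thus $\beta\le\exp(-D/(10s^2))$. ∎

## F Proof of Lemma 4.1

By monotonicity we may assume that $D=\mathrm{rk}(A,B)>0$. Map $a$ to the class of $a-a_0$ in $\overline G_A$, and $b$ to the class of $b-b_0$ in $\overline G_B$. By (2.1), the image distributions have bias at least $\varepsilon$.

Take $\xi=1/\alpha-2$ and the constant $c$ of Theorem 4.1. Set $x=(cD/\log(4/\varepsilon))^\alpha$, so that $D/x=c^{-\alpha}D^{1-\alpha}\log^\alpha(4/\varepsilon)$.

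If $x<1$, let $A'$ be the most likely fibre of the map to $\overline G_A$. It has probability at least $e^{-D}\ge e^{-D/x}$, and $\mathrm{rk}(A',B)=0$.

If $x\ge1$, the bound in Theorem 4.1 equals $\varepsilon/2$, so Assumption 4.1 fails. One of the two image distributions gives probability greater than $e^{-D/x}$ to a coset of a subgroup of logarithmic size at most $0.99D$. The preimage of that coset is the required set. ∎

## G Proof of Theorem 4.2

The mass and bias of a rectangle refer to $\mu\otimes\nu$ and to the conditional distributions on its sides. We first prove the following claim.

*A rectangle of rank at most $D$ and bias at least $\varepsilon$ contains a rectangle of rank at most $0.99D$, bias at least $\varepsilon/2$, and relative mass at least $(\varepsilon/2)e^{-K(D,\varepsilon/2)}$.*

Normalize the given rectangle to have mass $1$, and fix $f,g$ attaining its bias. For a subrectangle $\mathcal R$, put $w(\mathcal R)=\mathbb E[fg\chi\mathbf 1_{\mathcal R}]$. Begin with the whole rectangle. While the current rectangle has $|w|\ge\varepsilon/2$, both its mass and its bias are at least $\varepsilon/2$. Remove from it the subrectangle given by Lemma 4.1. That piece keeps one side whole, so what remains is again a rectangle.

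When the process stops, the removed pieces are disjoint and their values of $|w|$ sum to at least $\varepsilon/2$. Their masses sum to at most $1$, so one of them has bias at least $\varepsilon/2$. Every piece has the required rank and mass. This proves the claim.

Now set $D=d\log m$ and $L=\log(4/\varepsilon)>1$. If $L<D$, apply the claim $J=\lceil\log(D/L)/\log(100/99)\rceil$ times. The logarithm of the mass decreases by at most
$$\sum_{j<J}\Big(L+j+C(0.99^jD)^{1-\alpha}(L+j+1)^\alpha\Big)\le2LJ^2+CD^{1-\alpha}L^\alpha\le C'D^{1-\alpha}L^\alpha.$$
If $L\ge D$, skip this step.

In both cases we reach a rectangle $A\times B$ of rank at most $\min(D,L)\le D^{1-\alpha}L^\alpha$. Restrict $A$ to the most likely fibre of its map to $\overline G_A$. This costs a factor of at most $\exp(D^{1-\alpha}L^\alpha)$ and makes the rank $0$. Finally, fix the most likely values of $\chi(a,b_0)$ and $\chi(a_0,b)$, at a cost of at most $m^2$. By (2.1), $\chi$ is constant on the resulting rectangle, and so is $\langle a,b\rangle$. ∎

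## H Proof of Theorem 4.3

For $t\in\mathbb Z_m$, put $\chi_t(u,v)=\omega^{t\langle u,v\rangle}$. For $\mathcal I\subseteq\{1,\dots,k\}$, let $D_t(\mathcal I)\le d\log m$ be the rank of $\{u_i\}_{i\in\mathcal I}$ and $\{v_i\}_{i\in\mathcal I}$ under $\chi_t$. Call $t$ *inactive* if $\chi_t(u_i,v_j)=1$ for all $i,j\in\mathcal I$. The value $t=0$ is always inactive. Shrinking $\mathcal I$ increases no rank and keeps inactive values inactive.

Start with all $k$ indices. If $|\mathcal I|\ge2m$, the matching property gives
$$\sum_{t\in\mathbb Z_m}\mathbb E_{i,j\in\mathcal I}\,\chi_t(u_i,v_j)=\frac{m}{|\mathcal I|}\le\frac12.$$
The inactive values contribute at least $1$ to this sum. So some active $t$ has bias at least $1/(2m)$. We shrink $\mathcal I$ in one of two ways.

- If $D_t(\mathcal I)>0$, apply Lemma 4.1 and keep the indices whose $u_i$, or whose $v_i$, lies in the set it provides. This keeps at least a fraction $\exp(-CD_t(\mathcal I)^{1-\alpha})$ of the indices and multiplies $D_t$ by at most $0.99$.
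- If $D_t(\mathcal I)=0$, then (2.1) gives $\chi_t(u_i,v_j)=f(i)g(j)$, where $f$ takes values in the $m$-th roots of unity. The diagonal gives $g=1/f$. Keep the largest level set of $f$. This keeps at least a fraction $1/m$ of the indices and makes $t$ inactive.

A positive rank is at least $\log2$, so the process ends, and it ends with $|\mathcal I|<2m$. For each $t$, the logarithmic costs of steps of the first kind are dominated by a geometric series with sum at most $Cd^{1-\alpha}$. Each $t$ has at most one step of the second kind. Therefore
$$\log k\le\log(2m)+m\big(Cd^{1-\alpha}+\log m\big).\qquad∎$$

## References

Aggarwal, D., Dutta, P., Li, Z., Obremski, M. and Saraogi, S. (2025). Improved lower bounds for 3-query matching vector codes. *ITCS*.

Bayle, P. and Fan, J. (2022). Factor-augmented regularized model for hazard regression. arXiv:2210.01067.

Ben-Sasson, E., Lovett, S. and Ron-Zewi, N. (2014). An additive combinatorics approach relating rank to communication complexity. *Journal of the ACM*, 61.

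Ben-Sasson, E. and Zewi, N. (2011). From affine to two-source extractors via approximate duality. *STOC*.

Bhowmick, A., Dvir, Z. and Lovett, S. (2014). New bounds for matching vector families. *SIAM Journal on Computing*, 43.

Bourgain, J. (2005). More on the sum-product phenomenon in prime fields and its applications. *International Journal of Number Theory*, 1.

Bourgain, J. and Gamburd, A. (2008). Uniform expansion bounds for Cayley graphs of $SL_2(\mathbb F_p)$. *Annals of Mathematics*, 167.

Cohen, A. (2026). Preprint on sets of moderate doubling in $\mathbb F_2^n$. Cited from memory; no result from it is used.

Dvir, Z. and Gopi, S. (2016). 2-server PIR with subpolynomial communication. *Journal of the ACM*, 63.

Efremenko, K. (2012). 3-query locally decodable codes of subexponential length. *SIAM Journal on Computing*, 41.

Fan, J., Ke, Y. and Wang, K. (2020). Factor-adjusted regularized model selection. *Journal of Econometrics*, 216.

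Gowers, W. T., Green, B., Manners, F. and Tao, T. (2024). Marton's conjecture in abelian groups with bounded torsion. arXiv:2404.02244.

Gowers, W. T., Green, B., Manners, F. and Tao, T. (2025). On a conjecture of Marton. *Annals of Mathematics*, 201.

Grolmusz, V. (2000). Superpolynomial size set-systems with restricted intersections mod 6 and explicit Ramsey graphs. *Combinatorica*, 20.

Lovett, S. (2014). Recent advances on the log-rank conjecture in communication complexity. *Bulletin of the EATCS*, 112.

Lovett, S. (2016). Communication is bounded by root of rank. *Journal of the ACM*, 63.

Saraogi, S. (2026). Improved subexponential upper bounds for 3-restricted matching vector families. arXiv:2608.27859.

Tao, T. (2015). *Expansion in Finite Simple Groups of Lie Type*. American Mathematical Society.

Yekhanin, S. (2008). Towards 3-query locally decodable codes of subexponential length. *Journal of the ACM*, 55.
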